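\documentclass[12pt, leqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\nat}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\mf}{\mathfrak}
\newcommand{\start}{\mathsf{start}}
\newcommand{\halt}{\mathsf{stop}}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Tr}{Tr}

\title[Undecidability over function fields]{A short proof of undecidability for polynomial equations over function fields in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert's 10th Problem, algebraic function field, Frobenius endomorphism, halting problem}
\subjclass{Primary: 12L05. Secondary: 03B25, 11R58, 11U05.}

\begin{document}
\begin{abstract}
Let $F$ be a function field over a field $K$ of positive characteristic, and let $t \in F$ be transcendental over $K$.
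Daans showed that solvability in $F$ of polynomial equations with coefficients in $\zz[t]$ is undecidable, provided that $K$ has no algebraically closed subfield.
We give a short proof, which moreover needs no hypothesis on $K$.
It encodes the halting problem directly, by storing the tape of a machine in the digits of the exponents of a polynomial.
\end{abstract}
\maketitle

\section{Introduction}
Whether a computer program eventually stops can be rephrased as the question whether a certain polynomial has a zero in the integers.
This is how Davis, Putnam, Robinson and Matiyasevich answered Hilbert's Tenth Problem in the negative \cite{Mat70}, and the translation is famously intricate.
Over a function field of positive characteristic it turns out to be much easier, because the Frobenius endomorphism can be used to move the tape of a machine.

By a \emph{function field} $F/K$ we mean a finitely generated field extension which is not algebraic.
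For a finitely generated ring $R_0$ and a commutative $R_0$-algebra $R$, we say, as in \cite{Daans}, that \emph{$\Th_\exists(R, R_0)$ is undecidable} if no algorithm determines whether a given polynomial over $R_0$, in any number of variables, has a zero over $R$.

For a finite field $K$, undecidability of $\Th_\exists(K(t), \zz[t])$ is due to Pheidas \cite{Phe91} and, in characteristic $2$, to Videla \cite{Videla}.
After work of Kim and Roush \cite{KR92}, Shlapentokh \cite{Shl96} and Eisentr\"ager \cite{Eis03}, it was extended by Eisentr\"ager and Shlapentokh \cite{ES17} to all function fields of characteristic $p$ not containing $\overline{\ff_p}$, for a suitable ring of coefficients.
Daans then showed that a single arbitrary transcendental coefficient is enough.

\begin{thm}[{Daans \cite[Theorem 1.4]{Daans}}]\label{TI:Daans}
Let $F/K$ be a function field of characteristic $p > 0$, where $K$ has no algebraically closed subfield.
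For every $t \in F$ transcendental over $K$, $\Th_\exists(F, \zz[t])$ is undecidable.
\end{thm}

We give a new proof of this theorem, in the following stronger form.

\begin{thm}[see Theorem \ref{T:main}]\label{TI:main}
Let $F/K$ be any function field of characteristic $p > 0$.
For every $t \in F$ transcendental over $K$, $\Th_\exists(F, \zz[t])$ is undecidable.
\end{thm}

Our first aim is simplicity.
The proofs in \cite{ES17, Daans} follow the strategy of Pheidas, which has three parts.
One existentially defines the relation $\exists m\, (x = y^{p^m})$ on all of $F^2$.
One existentially defines an approximation to a valuation ring, which requires a local-global principle from class field theory.
Finally one interprets the structure $(\nat, +, \mid_p)$, whose existential undecidability \cite{Phe87} rests on \cite{Mat70}.
Of the first part we keep only the orbit of the single element $t$, for which one equation suffices in every characteristic.
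The other two parts are replaced by elementary arguments.
Beyond basic field theory, we use only the Hurwitz formula and the undecidability of the halting problem.
We do not recover the definability theorems of \cite{ES17, Daans}, which are of independent interest.

The second gain is that the hypothesis on $K$, which served to define the valuation, disappears.
Several cases where $K$ contains $\overline{\ff_p}$ were known with suitable coefficients; see \cite{Eis12, BDD, DaansLarge}.
For $\overline{\ff_p}(t)$ the problem is recorded in \cite[Question 1.6]{Daans}.
Very recently, Fehm obtained Theorem \ref{TI:main} for $F = K(t)$ with $K$ arbitrary \cite[Corollary 1.6]{Fehm}, by existentially defining $\overline{\ff_p}[t]$ in $\overline{\ff_p}(t)$; see also the related work of Pasten and Vidaux \cite{PV26}.
That argument again passes through $(\nat, +, \mid_p)$, and relies on a companion paper using finiteness of Tate--Shafarevich groups.
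We do not know of an earlier proof of Theorem \ref{TI:main} in general.

Here is the idea of the proof.
Fix a large power $Q$ of $p$, and represent a word $a_0 a_1 \ldots a_{\ell - 1}$ in the letters $0, \ldots, 4$ by the monomial $t^N$ with $N = \sum_\nu a_\nu Q^\nu$.
Writing this monomial as $t^{a} y^Q$ reads off the first letter $a$ and leaves the rest of the word in $y$.
Multiplying $y$ by $t^{cQ^{\ell - 1}}$ then appends the letter $c$.
Both operations are additive, so they can be applied to all configurations of a computation at once.
The existence of a halting computation thus becomes a finite system of equations, in which $\ell$ enters only through the element $t^{Q^{\ell - 1}}$.

After fixing notation in Section \ref{S:prelim}, we define the set of these elements in Section \ref{S:Frobenius}.
In Section \ref{S:polynomials} we show that systems of the relevant shape have only polynomial solutions.
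The system attached to a machine is studied in Section \ref{S:reduction}, and Section \ref{S:final} puts the pieces together.

\section{Preliminaries on function fields}\label{S:prelim}
We let $0 \in \nat$, and we count $1$ among the powers of any positive integer.
Up to and including Section \ref{S:reduction}, $k$ is an algebraically closed field of characteristic $p > 0$, $t$ is transcendental over $k$, and $L/k(t)$ is an extension of finite degree $n$, not necessarily separable.
We write $\mf g$ for the genus of $L/k$, and $v_P$ for the $\zz$-valuation at a place $P$ of $L/k$.

For $z \in L^\times$, let $\deg z$ be the number of poles of $z$, counted with multiplicity.
Clearly $\deg(z^m) = m \deg z$ for $m \in \nat$.
If $z \notin k$, then $\deg z = [L : k(z)]$, and $z$ takes every value in $k \cup \{\infty\}$ exactly $\deg z$ times, counted with multiplicity \cite[Theorem 1.4.11]{Sti09}.
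In particular $\deg t = n$, and $\deg(y/z) \leq \deg y + \deg z$ for $y, z \in L^\times$.

Every element of $L \setminus k$ has the form $w^h$, where $h$ is a power of $p$ and $w \notin L^p$.
For such $w$ the extension $L/k(w)$ is separable, and for every power $q$ of $p$ the elements $1, w, \ldots, w^{q-1}$ form a basis of $L$ over its subfield $L^q$ of $q$-th powers (see \cite[Proposition 3.10.2]{Sti09}).
Let $S$ be the set of places at which $w$ takes one of the values $0, 1, \infty$.
The Hurwitz formula gives $2 \mf g - 2 \geq -2 \deg w + (3 \deg w - \# S)$, which is Mason's inequality \cite{Mason}:
\begin{equation}\label{E:Mason}
\deg w \leq 2 \mf g - 2 + \# S.
\end{equation}

Below, ``sufficiently large'' always refers to a bound depending only on $L/k$ and $t$.

\section{Existentially defining the Frobenius orbit of $t$}\label{S:Frobenius}
Existential definitions of the Frobenius orbit of $t$ go back to Pheidas \cite{Phe91}; see \cite{ES17, Pasten, Daans} for general function fields.
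Like Pasten and Daans we argue with the Hurwitz formula, but we apply it to a single twisted Fermat equation.
That solutions of such equations come in Frobenius orbits is well known, see for example \cite{Koymans}.
For a large exponent of the form $Q-1$, only one orbit remains.

\begin{thm}\label{T:Frobenius}
Let $Q$ be a sufficiently large power of $p$, and let $u \in L$.
There exist $x, x' \in L$ with
\begin{equation}\label{E:Fermat}
u = t\, x^{Q-1} \qquad\text{and}\qquad 1 - u = (1-t)\, (x')^{Q-1}
\end{equation}
if and only if $u = t^q$ for a power $q$ of $Q$.
In this case one can take $x, x' \in \ff_p[t]$.
\end{thm}
\begin{proof}
If $u = t^q$ with $q$ a power of $Q$, take $x = t^{m}$ and $x' = (1-t)^{m}$ with $m = (q-1)/(Q-1)$.

For the converse, set $C = 4 \mf g + 6n$ and assume that $Q - 1 > 2C\sqrt{Q}$; in particular $Q - 1 > \max\{6, n\}$.
Suppose that \eqref{E:Fermat} holds.
Then $u \notin k$, since otherwise $t$ or $1-t$ would be a $(Q-1)$-th power, whereas both have degree $n$.
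Write $u = w^h$ with $h$ a power of $p$ and $w \notin L^p$, so that also $1 - u = (1-w)^h$.

Let $S$ be as in \eqref{E:Mason}.
There are at most $3n$ places at which $t$ takes one of the values $0, 1, \infty$.
At any other place in $S$, the function $w$ takes its value with multiplicity divisible by $Q-1$, by \eqref{E:Fermat} and because $h$ is coprime to $Q-1$.
Hence $\# S \leq 3n + \frac{3}{Q-1}\deg w \leq 3n + \frac12 \deg w$, and \eqref{E:Mason} yields $\deg w \leq C$.

Choose a power $q$ of $Q$ with $Q^{-1/2} \leq h/q \leq Q^{1/2}$, and set
$$ r = \min\{h, q\}, \qquad \alpha = w^{h/r}, \qquad \beta = t^{q/r}. $$
Then $\alpha$ and $\beta$ are non-constant of degree at most $C\sqrt{Q}$.
Therefore $\lambda = \alpha/\beta$ and $\lambda' = (1-\alpha)/(1-\beta)$ have degree less than $Q - 1$.
On the other hand,
$$ \lambda^r = \frac{x^{Q-1}}{t^{q-1}} \qquad\text{and}\qquad (\lambda')^r = \frac{(x')^{Q-1}}{(1-t)^{q-1}} $$
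are $(Q-1)$-th powers.
As $r$ is coprime to $Q-1$, the degrees of $\lambda$ and $\lambda'$ are divisible by $Q-1$, so $\lambda, \lambda' \in k$.
Now $\lambda \beta + \lambda'(1 - \beta) = 1$ and $\beta \notin k$ force $\lambda = \lambda' = 1$.
Thus $u = \alpha^r = \beta^r = t^q$.
\end{proof}

\section{Equations with only polynomial solutions}\label{S:polynomials}
From now on let $A = \{0, 1, 2, 3, 4\}$; this will be the alphabet of our machines.
In this section we prove the following.

\begin{thm}\label{T:polynomials}
Let $Q$ be a sufficiently large power of $p$.
Let $q$ be any power of $Q$, let $J$ be any finite set, and let $y_{j,a} \in L$ for $j \in J$ and $a \in A$.
Suppose that each of the elements
$$ z_j = \sum_{a \in A} t^a y_{j,a}^Q \qquad (j \in J) $$
is a $k$-linear combination of $1$ and the elements $t^{cQq} y_{i,a}$ with $i \in J$ and $a, c \in A$.
Then all $y_{j,a}$ lie in $k[t]$.
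\end{thm}

The first lemma will bound the poles of the $y_{j,a}$.

\begin{lem}\label{L:poles}
Let $Q > 4n$ be a power of $p$, let $P$ be a place, and let $y_0, \ldots, y_4 \in L$ be not all zero. Then
$$ v_P\Big(\sum_{a \in A} t^a y_a^Q\Big) \leq 4n + Q \min_{a \in A} v_P(y_a). $$
\end{lem}
\begin{proof}
Set $\pi = t$ if $P$ is a pole of $t$, and $\pi = t - t(P)$ otherwise, so that $1 \leq |v_P(\pi)| \leq n$.
The families $(t^a)_{a \in A}$ and $(\pi^a)_{a \in A}$ are bases of the same $k$-vector space, and $k$ is perfect.
Hence $\sum_a t^a y_a^Q = \sum_a \pi^a \tilde y_a^{Q}$, where $(\tilde y_a)$ is obtained from $(y_a)$ by an invertible matrix over $k$.
In particular $\min_a v_P(\tilde y_a) = \min_a v_P(y_a)$.
The non-zero terms $\pi^a \tilde y_a^{Q}$ have values which are pairwise distinct modulo $Q$.
So the sum has value $\min_a (a v_P(\pi) + Q v_P(\tilde y_a))$, and the bound follows.
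\end{proof}

For $m \in \nat$, let $L_m$ be the space of those $z \in L$ which have no poles apart from the poles $P$ of $t$, and which satisfy $v_P(z) \geq m v_P(t)$ at these.
Write $t = s^{e}$, where $s \notin L^p$ and $e \leq n$ is a power of $p$.
For a power $q$ of $p$, every $z \in L$ can be written uniquely as
$$ z = \sum_{0 \leq \nu < q} s^\nu \zeta_\nu^q \qquad (\zeta_\nu \in L). $$
We call the $\zeta_\nu$ the \emph{$q$-components} of $z$.
Substituting one such expansion into another shows that a $q'$-component of a $q$-component of $z$ is a $qq'$-component of $z$.
The next lemma is a variant of the finiteness statement behind Christol's theorem on algebraic power series \cite{Christol}.

\begin{lem}\label{L:components}
There is a finite-dimensional $k$-subspace $W \subseteq L$ which, for every power $q$ of $p$, contains the $q$-components of all elements of $L_{8q}$.
\end{lem}
\begin{proof}
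Let $\Tr$ be the trace of the separable extension $L/k(s)$.
Being a sum of field embeddings, it commutes with taking $p$-th powers.
If $z \in L_m$, then $z$ is integral over $k[s]$, and $z/t^m$ is integral over the valuation ring of $k(s)$ at infinity.
Hence $\Tr(z)$ is a polynomial in $s$ of degree at most $em$.

Fix a basis $B$ of $L/k(s)$ consisting of elements integral over $k[s]$, and fix $m$ with $B \subseteq L_m$.
Let $W$ be the space of all $\zeta \in L$ such that, for every $\theta \in B$, $\Tr(\theta \zeta)$ is a polynomial in $s$ of degree at most $e(m+8)$.
It has finite dimension because the trace form is non-degenerate.

Now let $z \in L_{8q}$ have $q$-components $\zeta_\nu$, and let $\theta \in B$.
Then $\theta^q z \in L_{(m+8)q}$, so
$$ \Tr(\theta^q z) = \sum_{0 \leq \nu < q} s^\nu \Tr(\theta \zeta_\nu)^q $$
is a polynomial in $s$ of degree at most $e(m+8)q$.
Its $q$-components $\Tr(\theta \zeta_\nu)$ are therefore polynomials in $s$ of degree at most $e(m+8)$.
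Thus $\zeta_\nu \in W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:polynomials}]
Let $W$ be as in Lemma \ref{L:components}.
The case $q = 1$ of that lemma shows that $1, t, \ldots, t^4 \in W$.
Fix any place.
Its residue field is $k$, so $W$ has a $k$-basis whose elements have pairwise distinct values there.
Let $Q > 4n + 1$ be so large that these values are also distinct modulo $Q$.
Then this basis, and hence every $k$-basis of $W$, is linearly independent over $L^Q$.

We first show that all $y_{j,a}$ lie in $L_{8q}$.
Let $P$ be a place at which $\mu = \min_{j,a} v_P(y_{j,a})$ is negative, and set $o = \max\{0, -v_P(t)\}$.
For an index $j$ at which the minimum is attained, the hypothesis and Lemma \ref{L:poles} give
$$ \mu - 4Qqo \leq v_P(z_j) \leq 4n + Q\mu. $$
Hence $-\mu \leq (4n + 4Qqo)/(Q-1) < 1 + 8qo$, so $\mu \geq -8qo$, as claimed.
(If $L = k(t)$, this already finishes the proof.)

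For $r \in \{1, Q, Q^2, \ldots, q\}$, let $V_r$ be the set consisting of $1$ and the $r$-components of all $y_{j,a}$, and let $M_r$ be the $k[t^{Qq/r}]$-submodule of $L$ generated by $V_r$.
We show by induction on $r$ that $M_r$ contains all $y_{j,a}$ and all $z_j$.
Since $M_r$ contains $1$ and is stable under multiplication by $t^{Qq}$, the hypothesis lets us deduce the statement for the $z_j$ from that for the $y_{j,a}$.
The latter is clear for $r = 1$.
Suppose that $r < q$ and $z_j \in M_r$.
As $k$ is perfect, we can write
$$ z_j = \sum_{\zeta \in V_r} f_\zeta^Q\, \zeta \qquad\text{with } f_\zeta \in k[t^{q/r}]. $$
Thus every $Q$-component of $z_j$ is a $k[t^{q/r}]$-linear combination of $Q$-components of elements of $V_r$, and so lies in $M_{Qr}$.
But the $y_{j,a}$ are $Q$-components of $z_j$, because $t^a = s^{ae}$ and $ae \leq 4n < Q$.
This completes the induction.

We have $V_q \subseteq W$ by Lemma \ref{L:components}.
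Extend $1, t, \ldots, t^4$ to a $k$-basis $\Omega$ of $W$.
Since $z_j \in M_q$, there are $f_\omega \in k[t]$ with
$$ \sum_{a \in A} y_{j,a}^Q\, t^a = z_j = \sum_{\omega \in \Omega} f_\omega^Q\, \omega. $$
As $\Omega$ is linearly independent over $L^Q$, we conclude that $y_{j,a} = f_{t^a} \in k[t]$.
\end{proof}

\section{A reduction from the halting problem}\label{S:reduction}
A \emph{queue machine} $\mathcal M$ consists of a finite set $I$ of states, two distinct states $\start, \halt \in I$, and a map $\delta : J \times A \to I \times A$, where $J = I \setminus \{\halt\}$.
It acts on pairs of a state and a word in $A^\ell$ by the rule
$$ (i,\ a_0 a_1 \ldots a_{\ell-1}) \longmapsto (j,\ a_1 \ldots a_{\ell - 1} c) \qquad\text{if } \delta(i, a_0) = (j, c). $$
We say that $\mathcal M$ \emph{accepts} $\ell$ if it leads from $(\start, 0^\ell)$ to $(\halt, 0^\ell)$ in finitely many steps.
It is well known that a Turing machine can be simulated by moving in one direction along a circular tape (compare the clockwise Turing machines of \cite{NW09}).
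We include the argument for the version we need.

\begin{lem}\label{L:halting}
No algorithm decides whether a given queue machine accepts some $\ell \geq 2$.
\end{lem}
\begin{proof}
Consider Turing machines $\mathcal T$ with symbols $0$ (blank) and $1$, whose tape is infinite to the right, and whose head starts on the first cell and moves at every step.
It is undecidable whether such a machine halts on the blank tape; falling off the left end counts as not halting.
Given $\mathcal T$, we construct a queue machine $\mathcal M$.
We read the letters $2, 3, 4$ as $\hat 0, \hat 1, \#$, where a hat marks the head of $\mathcal T$ and $\#$ marks both ends of the tape.

A state of $\mathcal M$ records a state of $\mathcal T$, the current phase of the procedure below, and one letter, called the register.
View the register followed by the word as a circular tape with $\ell + 1$ cells.
In one step, $\mathcal M$ sees the register and the first letter of the word.
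It may rewrite both, and then appends the former to the word and keeps the latter as its new register.
So $\mathcal M$ is a window of width two which travels around the circular tape.

Initially the register holds $\#$, and the first step rewrites $\# 0$ as $\# \hat 0$.
From then on, whenever the window shows the marked cell together with the neighbour to which $\mathcal T$ is about to move, $\mathcal M$ carries out this step of $\mathcal T$; if that neighbour is $\#$, it instead enters a state in $J$ which it never leaves.
In all other positions it changes nothing.
Once $\mathcal T$ has halted, $\mathcal M$ waits until the register holds $\#$.
It then makes one more round, replacing every letter other than $\#$ by $0$, and enters $\halt$ upon reading $\#$ again.
At that point the word is $0^\ell$.

Thus $\mathcal M$ accepts $\ell$ if and only if $\mathcal T$ halts without leaving the first $\ell$ cells.
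\end{proof}

Let $Q > 4$ be a power of $p$.
To a queue machine $\mathcal M$ we attach the following system in the unknowns $u$ and $y_{i,a}$ ($i \in J$, $a \in A$), with one equation for each $j \in I$:
\begin{equation}\label{E:machine}
[j = \halt] + \sum_{a \in A} t^a y_{j,a}^Q \;=\; [j = \start] + \sum_{\substack{i,\, a,\, c \\ \delta(i,a) = (j,c)}} u^{cQ} y_{i,a}.
\end{equation}
Here a bracket is $1$ if the condition inside holds and $0$ otherwise, and the sum on the left is omitted for $j = \halt$.
A precedent is the construction by Abramovich and Voloch \cite{AV96} of curves with many rational points, in which the polynomial solutions of an additive equation are likewise governed by the digits of their exponents.

\begin{thm}\label{T:reduction}
Let $\ell \geq 2$ and $u = t^{Q^{\ell - 2}}$.
If $\mathcal M$ accepts $\ell$, then \eqref{E:machine} has a solution with all $y_{i,a} \in \ff_p[t]$.
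Conversely, if \eqref{E:machine} has a solution with all $y_{i,a} \in k[t]$, then $\mathcal M$ accepts $\ell$.
\end{thm}
\begin{proof}
Note that $u^{cQ} = t^{cQ^{\ell-1}}$.
Consider the directed graph on $I \times \nat$ with the edges
$$ (i,\ a + Qm) \longrightarrow (j,\ m + cQ^{\ell - 1}) \qquad\text{for } \delta(i,a) = (j,c),\ m \in \nat. $$
Every vertex has at most one outgoing edge, and $(\halt, 0)$ has none.
If a word $a_0 \ldots a_{\ell-1}$ is identified with the number $\sum_\nu a_\nu Q^\nu$, then each step of $\mathcal M$ follows an edge.
So $\mathcal M$ accepts $\ell$ if and only if there is a path from $(\start, 0)$ to $(\halt, 0)$.

Given such a path, let $y_{i,a}$ be the sum of the monomials $t^m$ for which $(i, a + Qm)$ lies on the path.
Then both sides of \eqref{E:machine} equal the sum of the $t^N$ for which $(j, N)$ lies on the path.
Indeed, apart from the endpoints given by the brackets, the left side lists these vertices by their outgoing edges and the right side by their incoming edges.

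Conversely, take a solution in $k[t]$.
Call a vertex $(j, N)$ \emph{occupied} if $t^N$ occurs with non-zero coefficient in the polynomial given by either side of the $j$-th equation.
Only finitely many vertices are occupied, and $(\halt, 0)$ is one of them.
Let $(j, N) \neq (\start, 0)$ be occupied.
The right side of \eqref{E:machine} shows that $N = m + cQ^{\ell-1}$, where $t^m$ occurs in some $y_{i,a}$ with $\delta(i,a) = (j,c)$.
Then $t^{a + Qm}$ occurs on the left side of the $i$-th equation, since different summands there involve different exponents modulo $Q$.
Hence $(j, N)$ has the occupied predecessor $(i, a + Qm)$.

We can therefore walk backwards from $(\halt, 0)$ through occupied vertices for as long as we have not met $(\start, 0)$.
No vertex is repeated: outgoing edges are unique, so a vertex on a cycle cannot lead to $(\halt, 0)$.
The walk must thus end, and it ends in $(\start, 0)$.
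\end{proof}

\section{Proof of the main theorem}\label{S:final}
Theorem \ref{TI:main}, and with it Theorem \ref{TI:Daans}, is the case $R = F$ of the following.

\begin{thm}\label{T:main}
Let $F/K$ be a function field of characteristic $p > 0$, let $t \in F$ be transcendental over $K$, and let $R$ be a ring with $\ff_p[t] \subseteq R \subseteq F$.
Then $\Th_\exists(R, \zz[t])$ is undecidable.
\end{thm}
\begin{proof}
Extend $t$ to a transcendence basis $t, t_2, \ldots, t_d$ of $F/K$.
Inside an algebraic closure of $F$, let $k$ be the algebraic closure of $K(t_2, \ldots, t_d)$, and set $L = Fk$.
Then $t$ is transcendental over $k$, and $n = [L : k(t)]$ is finite.
Fix once and for all a power $Q > 4n$ of $p$ for which Theorems \ref{T:Frobenius} and \ref{T:polynomials} hold.

For a queue machine $\mathcal M$, let $\Sigma_{\mathcal M}$ be the system formed by \eqref{E:Fermat} and \eqref{E:machine}, in the unknowns $u$, $x$, $x'$ and $y_{i,a}$.
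It has coefficients in $\zz[t]$ and can be computed from $\mathcal M$.

If $\mathcal M$ accepts some $\ell \geq 2$, then by Theorems \ref{T:Frobenius} and \ref{T:reduction} the system $\Sigma_{\mathcal M}$ has a solution in $\ff_p[t] \subseteq R$.
Conversely, consider a solution in $R \subseteq L$.
By Theorem \ref{T:Frobenius} we have $u = t^q$ with $q = Q^{\ell - 2}$ for some $\ell \geq 2$.
By Theorem \ref{T:polynomials}, applied to the equations \eqref{E:machine} with $j \in J$, all $y_{i,a}$ lie in $k[t]$.
By Theorem \ref{T:reduction}, $\mathcal M$ accepts $\ell$.

Finally, $t$ is not a $Q$-th power in $L$, since $\deg t = n < Q$.
Two equations $f = 0$ and $g = 0$ are therefore equivalent over $R$ to the single equation $f^Q - t g^Q = 0$.
Applying this repeatedly to $\Sigma_{\mathcal M}$, we compute from $\mathcal M$ one polynomial over $\zz[t]$ which has a zero over $R$ if and only if $\mathcal M$ accepts some $\ell \geq 2$.
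The theorem now follows from Lemma \ref{L:halting}.
\end{proof}

\end{document}
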